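\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\DeclareMathOperator{\sfl}{sf}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\so}{\mathfrak{so}}

\title{Spectral flow and bifurcation of Einstein--Maxwell--Chern--Simons black holes without rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study stationary, asymptotically flat black holes in five-dimensional Einstein--Maxwell--Chern--Simons theory. For every coupling above the supergravity value $\lambda=1$, we prove that infinitely many curves of non-static black holes with a non-rotating horizon and zero angular momenta bifurcate from the Reissner--Nordstr\"om family. For $\lambda>233/208$ we obtain black holes whose only Killing field is the time translation. The proof rests on an estimate for the spectral flow of the Hessians of the action.
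\end{abstract}

\section{Introduction}
Let $g$ be a Lorentzian metric and $A$ a one-form on an oriented five-dimensional manifold. We set $F=dA$ and $|F|^2=\frac12F_{ab}F^{ab}$, we fix a real number $\lambda$, and we study the Einstein--Maxwell--Chern--Simons equations
\begin{equation}\label{EMCS}
\left\{
\begin{aligned}
&\Ric_{ab}=\tfrac32F_{ac}F_b{}^c-\tfrac12|F|^2g_{ab},\\
&d{*F}+\lambda\,F\wedge F=0,
\end{aligned}
\right.
\end{equation}
which are the Euler--Lagrange equations of
\begin{equation}\label{lagrangian}
\bigl(R_g-\tfrac32|F|^2\bigr)\vol_g-\lambda\,A\wedge F\wedge F.
\end{equation}
The case $\lambda=0$ is Einstein--Maxwell theory, and $\lambda=1$ is the bosonic part of minimal supergravity. Replacing $A$ by $-A$ changes the sign of $\lambda$, so we take $\lambda\geq0$. Let $\sigma$ be the round metric on $S^3$. For every $\lambda$ and $q\in(-1,1)$, the Reissner--Nordstr\"om black hole
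\begin{equation}\label{RN}
g_q=-f\,dt^2+\frac{dr^2}{f}+r^2\sigma,\quad A_q=\psi\,dt,\qquad f=\Bigl(1-\frac1{r^2}\Bigr)\Bigl(1-\frac{q^2}{r^2}\Bigr),\quad \psi=q\Bigl(1-\frac1{r^2}\Bigr),
\end{equation}
solves \eqref{EMCS}. These solutions form our trivial branch, with $q$ as the parameter.

We are concerned with two questions from the classification problem for \eqref{EMCS} (see \cite{HIreview} for a survey). Must a stationary, asymptotically flat black hole with a connected non-degenerate horizon have a rotational symmetry? And for which $\lambda$ is \eqref{RN} determined by its mass, its charge and the vanishing of its angular momenta? If the horizon rotates, then the rigidity theorem provides a rotational Killing field for analytic solutions, with or without a Chern--Simons term \cite{HIW,HI}. If it does not rotate, that is, if it is generated by $\partial_t$, then the classical argument passes through a staticity theorem \cite{SW} and static uniqueness \cite{GIS}. The Chern--Simons term obstructs the first of these steps.

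For $\lambda=1$ there are non-static black holes with a non-rotating horizon \cite{BMPV}, some of them with only one rotational symmetry \cite{KL}, but their horizons are degenerate. Gauntlett, Myers and Townsend \cite{GMT} suggested that $\lambda=1$ separates stability from instability. Kunz and Navarro-L\'erida \cite{KN} then found, numerically, non-static solutions with a non-degenerate non-rotating horizon for $\lambda>1$, and a failure of uniqueness for $\lambda>2$ (see also \cite{BKNR}). Their solutions are $U(2)$-symmetric, and for $\lambda<2$ all of those with zero angular momentum are static. In other matter models, asymptotically flat black holes without rotational symmetry have been found perturbatively or numerically \cite{RW,HR}. Bifurcation has been used to construct black holes rigorously for the Einstein--Klein--Gordon equations in \cite{CS}. We are not aware of an existence proof for any non-static asymptotically flat solution of \eqref{EMCS} with a non-degenerate non-rotating horizon.

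Our main result is Theorem \ref{main}. It shows that for every $\lambda>1$ there is a sequence $q_j\to1$ at which curves of non-static black holes bifurcate from \eqref{RN}. These have a non-degenerate non-rotating horizon $S^3$, exactly one rotational symmetry, and the same mass, charge and angular momenta as a Reissner--Nordstr\"om black hole. Thus uniqueness fails for all couplings above the supergravity value. For $\lambda>233/208\approx1.12$ there are also such curves on which $\partial_t$ is the only Killing field, so that the first question has a negative answer. In Proposition \ref{sharp} we show that no bifurcation of this kind occurs for $\lambda\leq1$. We do not know whether the constant $233/208$ is optimal, and we make no claim about solutions far from \eqref{RN}.

The action \eqref{lagrangian} is strongly indefinite on stationary fields, and so we detect bifurcation by the \textit{spectral flow} of its Hessians, as in the theory of Fitzpatrick, Pejsachowicz and Recht \cite{FPR}. We use the technique of \cite{PW,W} of estimating the spectral flow by comparison with simpler quadratic forms at the ends of the parameter interval, which does not require solving the linearised equations. The linear effect behind the estimate is due to Nakamura, Ooguri and Park \cite{NOP}. They showed that a large Chern--Simons term destabilises near-horizon geometries, and they observed in \cite[\S3.2]{NOP} that $AdS_2\times S^3$ is marginally stable for $\lambda=1$.

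In Section \ref{sect:setting} we turn \eqref{EMCS} into an elliptic variational problem. In Section \ref{sect:index} we locate the kernel of its linearisation and define an index whose jumps force bifurcation. Section \ref{sect:comparison} shows that this index is unbounded as $q\to1$, and in Section \ref{sect:cases} we choose two symmetry groups and determine the Killing fields of the new solutions. The appendix deals with static and pure gauge perturbations.

\section{A variational setting for \eqref{EMCS}}\label{sect:setting}
We orient $S^3$ as the boundary of the unit ball in $\R^4$, and the exterior region $\mathcal O=\R\times(1,\infty)\times S^3$ by $dt\wedge dr\wedge\vol_\sigma$. We also use Cartesian coordinates $x\in\R^4$ with $|x|=r$. By a \textit{black hole with non-rotating horizon} we mean a $t$-independent solution of \eqref{EMCS} on $\mathcal O$ with the following properties:
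\begin{itemize}
\item[(B1)] $\partial_t$ is timelike, and the level sets of $t$ are spacelike Cauchy hypersurfaces.
\item[(B2)] Up to terms whose $j$-th derivatives are $O(r^{-3/2-j})$ for $0\le j\leq3$, $g$ is the Minkowski metric and $A$ is a constant multiple of $dt$.
\item[(B3)] $(g,A)$ extends real analytically across $r=1$, which becomes a bifurcate Killing horizon of $\partial_t$ with bifurcation surface $S^3$.
\end{itemize}
We fix a closed subgroup $\Gamma\subset SO(4)$ and assume throughout:
\begin{itemize}
\item[(A1)] $\Gamma$ fixes no non-zero vector in $\R^4$.
\item[(A2)] $\Gamma$ fixes no non-zero element of $\so(4)$.
\end{itemize}

We work on the Euclidean section $M=\R^2\times S^3$, with polar coordinates $(\rho,\theta)$ on $\R^2$ and
\[r^2=1+\rho^2,\qquad d\theta=i\kappa\,dt,\qquad \kappa=1-q^2.\]
The second relation is a constant complex change of frame, and so it commutes with all tensorial operations on stationary fields. If $\iota$ is the reflection $\theta\mapsto-\theta$, then real $t$-independent tensors on $\mathcal O$ correspond to complex $\theta$-independent tensors $u$ on $\{\rho>0\}$ such that
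\begin{equation}\label{real}
\iota^\ast u=\overline u.
\end{equation}
We use the same symbol for both. Since $f=\rho^2(\rho^2+\kappa)/r^4$, the fields \eqref{RN} become a Riemannian metric and an imaginary one-form which are real analytic on all of $M$ and depend analytically on $q$.

Let $C^m_\delta$ be the real Banach space of sections $u$ of a complexified tensor bundle over $M$ which are locally $C^{m,1/2}$, are invariant under $\Gamma$ and the rotations of $\R^2$, satisfy \eqref{real}, and whose components in the frame $d\theta,dx_j$ obey
\[\sup_{R\geq2}R^\delta\|u(R\,\cdot)\|_{C^{m,1/2}(1\leq|x|\leq2)}<\infty.\]
We denote by $\langle\cdot,\cdot\rangle$ the complex bilinear $L^2$-pairing of $g_0$. By \eqref{real} it is real valued, but indefinite. Transposes $P^t$ refer to this pairing. We need the following standard fact (\cite{LM}, and \cite{MP} for H\"older spaces).
\begin{itemize}
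\item[(F)] Let $P$ be a smooth second order elliptic operator on $M$ which respects the above symmetries. Suppose that for $r\geq2$ it acts on $\theta$-independent sections as $P_\infty+\sum_{|\beta|\leq2}c_\beta\partial^\beta$, where $P_\infty$ is homogeneous and elliptic with constant coefficients on $\R^4$, and $\partial^jc_\beta=O(r^{|\beta|-3-j})$ for all $j$. Then $P:C^{m+2}_\delta\to C^m_{\delta+2}$ is Fredholm for $0<\delta<2$ and $m\geq0$. Its kernel does not depend on $m$ and $\delta$, and its range is the annihilator of $\ker P^t$.
\end{itemize}
The interval $(0,2)$ contains no exceptional weight because homogeneous solutions of $P_\infty$ on $\R^4\setminus\{0\}$ have degree $\geq0$ or $\leq-2$.

We write $(g,A)=(g_q+h,A_q+\alpha)$, and we let $\X=C^3_{3/2}$ and $\mathcal Y=C^1_{7/2}$ be the corresponding spaces of pairs $u=(h,\alpha)$. On $M$ the Lagrangian \eqref{lagrangian} becomes, up to a constant factor,
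\begin{equation}\label{euclid}
\bigl(R_g-\tfrac32|F|^2\bigr)\vol_g-i\lambda\,A\wedge F\wedge F.
\end{equation}
Let $\mathcal E_q(u)$ be its Euler--Lagrange expression with respect to $\langle\cdot,\cdot\rangle$. This satisfies \eqref{real} because $\iota$ reverses the orientation. To fix the gauge, we set
\[D_qu=(\dv_{g_q}h,\dv_{g_q}\alpha),\qquad \Phi_q(u)=\mathcal E_q(u)+D_q^tD_qu,\qquad L_q=\Phi_q'(0).\]

\begin{lemma}\label{setting}
The map $\Phi$ is real analytic from a neighbourhood of $(-1,1)\times\{0\}$ in $\R\times\X$ to $\mathcal Y$, and $\Phi_q(0)=0$. Moreover:
\begin{itemize}
\item[(i)] $\langle\Phi_q'(u)v,w\rangle=\langle v,\Phi_q'(u)w\rangle$ for $v,w\in\X$. The operator $L_q$ satisfies (F), and so it has index $0$.
\item[(ii)] If $L_qu=0$, then $D_qu=0$ and $u$ solves the linearisation of \eqref{EMCS}.
\item[(iii)] If $\Phi_q(u)=0$ and $u$ is sufficiently small, locally uniformly in $q$, then $(g_q,A_q)+u$ is a black hole with non-rotating horizon.
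\end{itemize}
\end{lemma}

\begin{proof}
At infinity, the terms of $\mathcal E_q(u)$ are $\partial^2g$, $\partial F$ and products of two of the quantities $\partial g$ and $F$, with coefficients that are analytic in $g$. This gives the mapping property and the analyticity. As $\Phi_q$ is the Euler--Lagrange expression of a local Lagrangian, $\Phi_q'(u)$ is formally symmetric. The boundary terms at radius $R$ are $O(R^3R^{-3/2}R^{-5/2})$ and so vanish in the limit.

The infinitesimal gauge transformations at $(g,A)$ are
\[K_u(V,\phi)=(\mathcal L_Vg,\;i_VF+d\phi).\]
The principal symbol of $\mathcal E_q'(0)$ is that of the linearised Einstein and Maxwell operators. It is symmetric, and its kernel is the image of the symbol of $K_0$. The symbol of $D_q$ is an isomorphism on this kernel. Hence $L_q$ is elliptic, and (i) follows.

The operator
\[D_qK_0(V,\phi)=\bigl(\dv\mathcal L_Vg_q,\;\Delta\phi+\dv(i_VF_q)\bigr)\]
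satisfies (F) and is triangular. Its diagonal entries are formally selfadjoint with respect to $g_q$. Integration by parts shows that they are injective, since $g_q$ has no decaying Killing field. Therefore
\begin{equation}\label{FP}
D_qK_0\ \text{ and }\ K_0^tD_q^t\ \text{ are isomorphisms }\ C^2_\delta\to C^0_{\delta+2},\qquad 0<\delta<2,
\end{equation}
and the same holds for $K_u^tD_q^t$ if $u$ is small. Gauge invariance gives $K_u^t\mathcal E_q(u)=0$. Thus $\Phi_q(u)=0$ implies $K_u^tD_q^t(D_qu)=0$, and so $D_qu=0$ and $\mathcal E_q(u)=0$. The linearised argument gives (ii).

It remains to check (B1)--(B3). Property (B2) holds by the definition of $\X$. In a static orthonormal frame of $g_q$ on $\mathcal O$, the metric $g$ is uniformly close to the Minkowski metric. This implies (B1), as the optical metric $f^{-2}dr^2+f^{-1}r^2\sigma$ is complete. By elliptic regularity \cite{Morrey}, $u$ is real analytic on $M$. Being rotation invariant, $(g,A)$ is built near $\rho=0$ from $d\rho^2+\rho^2d\theta^2$, $d(\rho^2)$, $\rho^2d\theta$ and tensors on $S^3$ which depend analytically on $\rho^2$. In the Kruskal coordinates $U_\pm=\rho e^{\pm\kappa t}$ we have
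\[\rho^2=U_+U_-,\qquad d\rho^2+\rho^2d\theta^2=dU_+dU_-,\qquad\rho^2d\theta=\tfrac i2(U_-dU_+-U_+dU_-).\]
So the Lorentzian solution extends analytically to small negative values of $U_+U_-$, and $\partial_t=\kappa(U_+\partial_{U_+}-U_-\partial_{U_-})$ has the bifurcate Killing horizon $\{U_+U_-=0\}$.
\end{proof}

We call $q^\ast$ a \textit{bifurcation point} if there is a real analytic curve $(q(\tau),u(\tau))$ of zeros of $\Phi$ which starts at $(q^\ast,0)$ and has $u(\tau)\neq0$ for small $\tau>0$. The first non-zero Taylor coefficient of $u(\tau)$ then belongs to $\ker L_{q^\ast}$.

Finally, we recall from \cite{FPR} what we need about the spectral flow. It assigns an integer $\sfl(Q,[q_0,q_1])$ to every norm continuous path of bounded Fredholm quadratic forms $Q_q$ on a Hilbert space with non-degenerate ends, and it has the following properties:
\begin{itemize}
\item[(S1)] It vanishes if all $Q_q$ are non-degenerate, and it is additive under concatenation and direct sums.
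\item[(S2)] It is unchanged if $Q_q$ is composed with a continuous path of isomorphisms.
\item[(S3)] If the Morse indices are finite, then it equals $\mu_{Morse}(Q_{q_0})-\mu_{Morse}(Q_{q_1})$.
\item[(S4)] If $Q_q$ are the Hessians of a $C^2$ family of functionals at a common critical point $0$ and the spectral flow is not zero, then non-zero critical points accumulate at $(q^\ast,0)$ for some $q^\ast\in(q_0,q_1)$.
\end{itemize}
We will use (S4) only in finite dimensions.

\section{An index for the linearised equations}\label{sect:index}
From now on $0\leq q<1$. The involution $(h,\alpha)\mapsto(\iota^\ast h,-\iota^\ast\alpha)$ splits $\X$ into an even and an odd part. Even elements are the static, purely electric perturbations. Odd elements consist of mixed terms $h_{tj}$ and a spatial one-form $\alpha$. The involution fixes \eqref{RN}, and it preserves the Einstein--Maxwell Lagrangian and the gauge fixing term. The Hessian of the Chern--Simons term is a multiple of $\alpha\wedge d\alpha\wedge F_q$, which involves only the odd part. Hence $L_q$ respects the splitting.

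The coexact one-forms on $S^3$ are spanned by the spaces
\[E_k=\{Y:\ {*dY}=kY\},\qquad k\in\mathbb Z,\ |k|\geq2.\]
These are pairwise inequivalent irreducible representations of $SO(4)$, and none of them occurs in the functions on $S^3$. As $L_q$ commutes with the isotypic projections, it respects the subspaces $\X_k$ of odd elements of type $E_k$. If $Y$ runs through an $L^2$-orthonormal basis of the fixed space $E_k^\Gamma$, then $\X_k$ consists of sums of perturbations
\begin{equation}\label{mode}
h=2r^2b(r)\,dt\cdot Y,\qquad\alpha=a(r)\,Y.
\end{equation}
Smoothness on $M$ means that $a$ and $b$ are smooth on $[1,\infty)$ and $b(1)=0$. The decay in $\X$ means that $a=O(r^{-1/2})$ and $b=O(r^{-5/2})$, with derivatives. The spaces $E_{\pm2}$ consist of the duals of Killing fields, so $\X_{\pm2}=0$ by (A2).

Let us compute the Hessian on \eqref{mode}. The gauge fixing term does not contribute, because $Y$ is coclosed. Since \eqref{RN} is a critical point, we may use any curve of fields with the tangent \eqref{mode}. We keep the lapse $\sqrt f$ and the spatial metric fixed and introduce the shift vector $bY^\sharp$, where $\sharp$ and all norms of $Y$ refer to $\sigma$. Then the second fundamental form $\mathrm{II}$ of the slices is trace free, and up to a divergence $R_g$ changes by
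\[|\mathrm{II}|^2=\frac{1}{4f}\bigl(2fr^2b'^2|Y|^2+b^2|\mathcal L_{Y^\sharp}\sigma|^2\bigr),\qquad\text{where}\quad\int_{S^3}|\mathcal L_{Y^\sharp}\sigma|^2=2(k^2-4).\]
The second order part of $|F|^2$ is $(fa'^2r^{-2}+k^2a^2r^{-4}+2\psi'a'b)|Y|^2$, with $\psi'=2qr^{-3}$. That of $A\wedge F\wedge F$ is $3\alpha\wedge d\alpha\wedge F_q$ up to an exact form. The volume density remains $r^3$. So the second order part of \eqref{lagrangian}, integrated over a slice, is $-Q_{q,k}(a,b)$, where
\begin{equation}\label{Q}
Q_{q,k}(a,b)=\int_1^\infty\Bigl[\frac32\Bigl(rfa'^2+\frac{k^2a^2}r\Bigr)-\frac{6\lambda qk}{r^3}a^2+6q\,a'b-\frac{r^5b'^2}2-\frac{(k^2-4)r^3b^2}{2f}\Bigr]dr.
\end{equation}
The same computation shows that orthogonal eigenforms do not interact. We denote the direct sum of the forms \eqref{Q} by $Q_q$. For $u,v$ in a finite sum of spaces $\X_k$ we obtain
\begin{equation}\label{LQ}
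\langle L_qu,v\rangle=-\frac{4\pi}{\kappa}\,Q_q(u,v),
\end{equation}
where no boundary terms arise at $r=1$ since $f$ and $b$ vanish there. The Euler--Lagrange equation of \eqref{Q} with respect to $b$ is
\begin{equation}\label{beq}
f\,(r^5b'+6qa)'=(k^2-4)\,r^3b.
\end{equation}

\begin{lemma}\label{kernel}
The kernel of $L_q$ is contained in $\X_c:=\bigoplus_{3\leq k<4\lambda}\X_k$, and $L_0$ is invertible.
\end{lemma}

\begin{proof}
The even part of the kernel is trivial by Lemma \ref{static}. Next let $u\in\ker L_q$ be odd and without coexact components. We represent it by $g=-f(dt+\omega)^2+f^{-1}dr^2+r^2\sigma$ and $A=A_q+\alpha$. The second order part of \eqref{lagrangian} is then
\[\bigl(\tfrac12f|d\omega|^2-\tfrac32|G|^2\bigr)\vol_{g_q}-3\lambda\,\alpha\wedge d\alpha\wedge F_q,\qquad G=d\alpha-d\psi\wedge\omega.\]
Both $d\omega$ and $G$ have the form $dr\wedge d\eta$ for functions $\eta$. We vary first $\alpha$ and then $\omega$ by $p\,dr$, where $p$ is an arbitrary test function. The Chern--Simons term does not contribute, as $F_q$ is a multiple of $dr\wedge dt$. We find that both functions $\eta$ are harmonic on each sphere, so $G=d\omega=0$. Thus $\omega=d\chi$ and $\alpha=\psi\,d\chi+d\phi$, which is a gauge transformation with $V=\chi\partial_t$. By Lemma \ref{gauge}, $u=0$.

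If $k\leq-3$, or $k\geq\max\{3,4\lambda\}$, or $q=0$, then $Q_{q,k}(a,0)$ is positive definite and $Q_{q,k}(0,b)$ is negative definite. Testing an element $(a,b)$ of the kernel against $(a,-b)$ shows that it vanishes.
\end{proof}

As $L_q$ is an analytic family of Fredholm operators of index $0$, it follows that the set
\[\Sigma=\{q\in[0,1):\ \ker L_q\neq0\}\]
has no accumulation point in $[0,1)$.

Let $H=H_+\oplus H_-$ be the completion of the smooth compactly supported elements of $\X_c$, where the components $a$ and $b$ carry the norms
\[\|a\|^2_{H_+}=\int_1^\infty\Bigl(rf_0a'^2+\frac{a^2}r\Bigr)dr,\qquad\|b\|^2_{H_-}=\int_1^\infty\Bigl(r^5b'^2+\frac{r^3b^2}{f_0}\Bigr)dr,\qquad f_0=1-r^{-2}.\]
Then $\X_c\subset H$, the norm of $H$ controls $\|r^{-1}u\|_{L^2(M)}$, and \eqref{LQ} extends to $v\in H$. The forms $Q_q$ are bounded on $H$ and norm continuous in $q$. An element of $\ker Q_q$ is a distributional solution of $L_qu=0$ on $M$. By scaled elliptic estimates it lies in $C^3_1$, and so in $\X$ by (F). Hence $\ker Q_q=\ker L_q$.

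The form $-Q_q$ is coercive on $H_-$. On $H_+$ the form $Q_q$ is coercive up to the term containing $\int r^{-3}a^2\,dr$, which is compact by Rellich's theorem on $\R^2$ and the decay of the weight. Consequently
\[Q^{red}_q(a):=\max_{b\in H_-}Q_q(a,b)\geq Q_q(a,0)\]
is a Fredholm form on $H_+$ of finite Morse index, and we define the \textit{index}
\[i(q)=\mu_{Morse}(Q_q^{red}).\]

\begin{theorem}\label{index}
Let $\Gamma$ satisfy (A1)--(A2), and let $q_0<q_1$ belong to $[0,1)\setminus\Sigma$. If $i(q_0)\neq i(q_1)$, then $(q_0,q_1)$ contains a bifurcation point.
\end{theorem}

\begin{proof}
Let $T_qa$ be the maximiser in the definition of $Q_q^{red}$. The isomorphisms $(a,b)\mapsto(a,b+T_qa)$ transform $Q_q$ into the direct sum of $Q_q^{red}$ and $Q_q|_{H_-}$. So $Q_q$ is Fredholm, and (S1)--(S3) give
\[\sfl(Q,[q_0,q_1])=i(q_0)-i(q_1)\neq0.\]
Hence there is $q^\ast\in\Sigma\cap(q_0,q_1)$ such that $\sfl(Q,J)\neq0$ for all small intervals $J$ centred at $q^\ast$.

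The action is not defined on $H$, and so we reduce to finite dimensions before we apply (S4). Let $n_1,\dots,n_d$ be a basis of $\ker L_{q^\ast}$, and choose smooth compactly supported $e_j\in\X_c$ such that $\langle n_l,e_j\rangle=\delta_{jl}$. By (F), the $e_j$ span a complement of the range of $L_{q^\ast}$. By the implicit function theorem, the equations
\[\Phi_q(u)=\sum_jc_je_j,\qquad\langle u,e_j\rangle=y_j\quad(1\leq j\leq d)\]
determine $u$ and $c$ as real analytic functions of $(q,y)$ near $(q^\ast,0)$, which vanish for $y=0$. Differentiating them, we find for $v_l=\partial u/\partial y_l$ that
\[\frac{\partial c_j}{\partial y_l}=\langle\Phi_q'(u)v_l,v_j\rangle.\]
This matrix is symmetric by Lemma \ref{setting}(i). Thus $-c(q,\cdot)$ is the gradient of a function $\varphi_q$ on a ball in $\R^d$.

Now let $y=0$. Then $v_l\in\X_c$ by uniqueness, and by \eqref{LQ} the Hessian of $\varphi_q$ is a positive multiple of the matrix $(Q_q(v_j,v_l))$. Moreover, $L_qv_l$ is a combination of the $e_j$, so $v_l$ is $Q_q$-orthogonal to
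\[H'=\{w\in H:\ \langle w,e_j\rangle=0\text{ for all }j\}.\]
The space $H'$ is a complement of the span of the $v_l$, and in particular of $\ker Q_{q^\ast}$. So $Q_q|_{H'}$ is non-degenerate for $q$ near $q^\ast$. By (S1) and (S2), the Hessians of $\varphi_q$ have spectral flow $\sfl(Q,J)\neq0$ on $J$. They are degenerate only at $q^\ast$, and so (S4) shows that $(q^\ast,0)$ lies in the closure of the semianalytic set $\{c=0,\ y\neq0\}$. The curve selection lemma yields the required analytic curve.
\end{proof}

\section{Comparison with the extremal black hole}\label{sect:comparison}
The form $Q_q^{red}$ is non-local, and we now bound it from above by a local one. Let $k\geq3$ and $\mu=\sqrt{3(k^2-4)}$. For $w=(a,c):(1,\infty)\to\R^2$ and $0\leq q\leq1$ we set
\begin{equation}\label{S}
S_q(w)=\int_1^\infty\Bigl[rf|w'|^2+\Bigl(\frac{k^2}r+\frac{12q^2}{r^5}\Bigr)|w|^2-\frac4{r^3}\,w\cdot M_qw\Bigr]dr,\qquad
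M_q=\begin{pmatrix}\lambda qk&q\mu/2\\ q\mu/2&2+2q^2\end{pmatrix}.
\end{equation}
Similar variables are used for $\lambda=0$ in \cite{KI}, and for planar horizons in \cite[\S4.1]{NOP}. We claim that, with $p=\mu r^2c$,
\begin{equation}\label{identity}
Q_{q,k}(a,b)=\frac32S_q(a,c)-\int_1^\infty\Bigl[\frac{(r^5b'+6qa-p)^2}{2r^5}+\frac{(fp'-(k^2-4)r^3b)^2}{2(k^2-4)r^3f}\Bigr]dr.
\end{equation}
Here $(a,b)$ is any smooth mode \eqref{mode} in $\X$, and $c$ is any smooth function on $[1,\infty)$ with the same decay as $a$. Indeed, we have $\int6qa'b=\int\bigl((p-6qa)b'+p'b\bigr)$. After completing the squares in $b'$ and $b$, the terms that remain are
\[Q_{q,k}(a,0)+\int_1^\infty\Bigl[\frac{(p-6qa)^2}{2r^5}+\frac32rf\Bigl(c'+\frac{2c}r\Bigr)^2\Bigr]dr.\]
This equals $\frac32S_q(a,c)$, because $\int4fcc'=-\int2f'c^2$ and $4f/r-2f'=4r^{-1}-8(1+q^2)r^{-3}+12q^2r^{-5}$.

We introduce the numbers
\[\lambda_k=\frac{k^2+1}{4k}+\frac{3}{k(k^2-3)},\qquad\text{so that}\quad\lambda_3=1,\quad\lambda_4=\frac{233}{208}.\]

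\begin{theorem}\label{comparison}
Let $\Gamma$ satisfy (A1)--(A2). If $E_k^\Gamma\neq0$ and $\lambda>\lambda_k$ for some $k\geq3$, then $i(q)\to\infty$ as $q\to1$, and there is a sequence of bifurcation points converging to $1$.
\end{theorem}

\begin{proof}
Note that $k<4\lambda$, so $\X_k\subset\X_c$. Let $\nu$ be the larger eigenvalue of $M_1$, and $e$ a unit eigenvector. The first component of $e$ is not zero, as $\mu\neq0$. We have
\[\det\Bigl(\frac{k^2+13}4-M_1\Bigr)=\frac{k(k^2-3)}4\,(\lambda_k-\lambda)<0,\]
and therefore $k^2+12-4\nu<-1$. The constant in Hardy's inequality $\int_0^\infty4x^2\zeta'^2\geq\int_0^\infty\zeta^2$ is sharp, so there is $\zeta\in C_c^\infty(0,\infty)$ with
\[I:=\int_0^\infty\bigl(4x^2\zeta'^2+(k^2+12-4\nu)\zeta^2\bigr)dx<0.\]
Put $w_\varepsilon(r)=\zeta((r-1)/\varepsilon)\,e$. For $q=1$ we have $f=4(r-1)^2+O((r-1)^3)$, and so $\varepsilon^{-1}S_1(w_\varepsilon)\to I$ as $\varepsilon\to0$.

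Given $d\in\mathbb N$, choose $d$ functions $w_\varepsilon$ with disjoint supports and $S_1(w_\varepsilon)<0$. Then $S_q$ is negative definite on their span for all $q$ close to $1$. By \eqref{identity} and density, $Q_q^{red}(a)\leq\frac32S_q(a,c)$. The first components of these functions are linearly independent, and hence $i(q)\geq d$ for $q$ close to $1$. Since $i(q)$ is finite for each $q<1$ and $\Sigma$ is discrete, the second assertion follows from Theorem \ref{index}.
\end{proof}

The identity \eqref{identity} also shows that the threshold $\lambda_3=1$ cannot be lowered.

\begin{prop}\label{sharp}
If $0\leq\lambda\leq1$, then $L_q$ is invertible for all $q\in[0,1)$ and all $\Gamma$ satisfying (A1)--(A2). In particular, there is no bifurcation point.
\end{prop}

\begin{proof}
By Lemma \ref{kernel} we need only consider $k=3$. Let $(a,b)$ be in the kernel, and take $p=r^5b'+6qa$. By \eqref{beq} and \eqref{identity}, $w=(a,c)$ satisfies $S_q(w)=0$. In the variable $z=r^{-2}$ we have $f=(1-z)(1-q^2z)$ and
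\[2S_q(w)=\int_0^1\Bigl[4zf|w_z|^2+\Bigl(\frac9z+12q^2z\Bigr)|w|^2-4w\cdot M_qw\Bigr]dz.\]
Let $\beta=(1-z)(\frac32-q^2z)$. We subtract the non-negative integral of $4zf\,|w_z-\beta w/(zf)|^2$ and integrate by parts, noting that $\beta|w|^2$ vanishes at both ends. Since
\[\frac9z+12q^2z-4\Bigl(\beta_z+\frac{\beta^2}{zf}\Bigr)=14+8q^2+\frac{1-q^2}{1-q^2z}\geq15+7q^2,\]
we obtain $0\geq\int_0^1w\cdot(15+7q^2-4M_q)w\,dz$. The diagonal entries of this matrix are $15+7q^2-12\lambda q>10q^2$ and $7-q^2>6$, and the square of its off-diagonal entry is $60q^2$. So it is positive definite and $w=0$. Then $b'=0$, and hence $b=0$.
\end{proof}

\section{The cases $k=3$ and $k=4$}\label{sect:cases}
We identify $\R^4$ with $\mathbb C^2$ by $z_1=x_0+ix_1$ and $z_2=x_2+ix_3$, and we write $\varphi_j=\arg z_j$. We consider the following two subgroups of $SO(4)$:
\begin{itemize}
\item $\Gamma_3$ is generated by complex conjugation and the flow of $Z_0=\partial_{\varphi_1}-2\partial_{\varphi_2}$.
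\item $\Gamma_4$ is generated by $-\mathrm{id}$ and the tetrahedral group, which acts on $(x_1,x_2,x_3)$ by cyclic permutations and changes of two signs.
\end{itemize}

\begin{lemma}\label{groups}
For $k=3,4$, the group $\Gamma_k$ satisfies (A1)--(A2), and $E_k^{\Gamma_k}\neq0$. If $Y\neq0$ is any $\Gamma_k$-invariant coexact one-form on $S^3$, then $\mathfrak s=\{Z\in\so(4):\mathcal L_ZY=0\}$ is the Lie algebra of $\Gamma_k$.
\end{lemma}

\begin{proof}
Assumption (A1) is clear. The centraliser of $Z_0$ is spanned by $\partial_{\varphi_1}$ and $\partial_{\varphi_2}$, and conjugation acts on it by $-1$. The tetrahedral group acts on both summands of $\so(4)=\Lambda^+\oplus\Lambda^-$ by its absolutely irreducible representation $\R^3$. This gives (A2).

Let $\Omega$ be a non-zero closed self-dual two-form on $\R^4$ whose coefficients are homogeneous of degree $k-2$. The restriction $Y$ of $i_x\Omega$ to $S^3$ satisfies $dY=k\,\Omega|_{S^3}=k\,{*Y}$, and so it is a non-zero element of $E_k$. The forms
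\[\Omega=\operatorname{Re}(z_1\,dz_1\wedge dz_2)\qquad\text{and}\qquad\Omega=\sum_{\text{cyclic in }1,2,3}x_2x_3\,(dx_0\wedge dx_1+dx_2\wedge dx_3)\]
are of this type, and they are invariant under $\Gamma_3$ and $\Gamma_4$, respectively.

Now let $k=3$, and suppose that $\mathfrak s$ is larger than $\R Z_0$. An element of a subalgebra $\mathfrak{su}(2)\subset\so(4)$ has weights proportional to $(1,\pm1)$ or $(1,0)$, so $Z_0$ lies in no such subalgebra. Hence $\mathfrak s$ has rank two and contains $\partial_{\varphi_1}$ and $\partial_{\varphi_2}$. Thus $Y=p_0\,d|z_1|+p_1\,d\varphi_1+p_2\,d\varphi_2$ with functions $p_j$ of $|z_1|$. Invariance under conjugation forces $p_1=p_2=0$. So $Y$ is closed as well as coexact, which is impossible.

For $k=4$, the subalgebra $\mathfrak s$ is a submodule of $\R^3\oplus\R^3$. The three-dimensional submodules are $\{(c_+v,c_-v):v\in\R^3\}$, and they are subalgebras only if $c_+c_-(c_+-c_-)=0$. So if $\mathfrak s\neq0$, then it contains $\Lambda^+$, $\Lambda^-$ or the rotations of $(x_1,x_2,x_3)$. In the first two cases $Y$ is left or right invariant on $S^3=SU(2)$. It is then dual to a Killing field, contrary to (A2). In the last case $Y=p(x_0)\,dx_0$ is closed, which is again impossible.
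\end{proof}

In what follows, mass means the Komar mass, charge means the flux of ${*F}$ at infinity, and the angular momenta are those of Arnowitt, Deser and Misner. We regard rescalings of \eqref{RN} as Reissner--Nordstr\"om solutions as well. We can now prove our main result.

\begin{theorem}\label{main}
Let $\lambda>1$. There is a sequence $q_j\to1$ such that a real analytic curve of solutions of \eqref{EMCS} issues from each $(g_{q_j},A_{q_j})$. For small $\tau>0$, the solutions on these curves are non-static black holes with non-rotating horizon in the sense of (B1)--(B3). Their angular momenta vanish, and each of them has the same mass and charge as a non-extremal Reissner--Nordstr\"om black hole. Moreover:
\begin{itemize}
\item[(i)] The sequence and the curves can be chosen such that the Killing fields of these black holes are spanned by $\partial_t$ and $\partial_{\varphi_1}-2\partial_{\varphi_2}$.
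\item[(ii)] If $\lambda>233/208$, then they can also be chosen such that every Killing field is a constant multiple of $\partial_t$.
\end{itemize}
\end{theorem}

\begin{proof}
We take $\Gamma=\Gamma_3$ for (i) and $\Gamma=\Gamma_4$ for (ii). Lemma \ref{groups} and Theorem \ref{comparison} provide the bifurcation points, and by Lemma \ref{setting}(iii) the curves consist of black holes. Let $q^\ast>0$ be one of these points, and put $\varepsilon=\|u(\tau)\|_\X$. As $\tau\to0$, the quotient $u(\tau)/\varepsilon$ converges to a non-zero element $(h_0,\alpha_0)$ of $\ker L_{q^\ast}$. By Lemma \ref{kernel},
\[h_0=2r^2\,dt\cdot B(r),\qquad B(r)\in\bigoplus_{3\leq k<4\lambda}E_k^\Gamma.\]
Here $B\not\equiv0$, since otherwise \eqref{beq} and the decay of $a$ would give $\alpha_0=0$.

We first determine the Killing fields. Those of $g_q$ on any connected open subset of $\mathcal O$ form the space $\mathfrak k=\R\partial_t\oplus\so(4)$. Let $\mathfrak k_0\subset\mathfrak k$ be spanned by $\partial_t$ and the Lie algebra of $\Gamma$, and let $\mathcal K=[0,1]\times[2,3]\times S^3\subset\mathcal O$. Every vector field $W$ satisfies the usual prolongation identity
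\begin{equation}\label{prolong}
\nabla^2W=\mathrm{Riem}\star W+\nabla(\mathcal L_Wg_q)\star1,
\end{equation}
in which the two terms stand for linear algebraic expressions in $W$ and $\nabla(\mathcal L_Wg_q)$. Together with the Arzel\`a--Ascoli theorem this gives, uniformly for $q$ near $q^\ast$,
\begin{equation}\label{korn}
\|W\|_{C^2(\mathcal K)}\leq C\,\|\mathcal L_Wg_q\|_{C^1(\mathcal K)}\qquad\text{if }W\perp\mathfrak k,
\end{equation}
where orthogonality refers to a fixed $L^2$ scalar product on $\mathcal K$.

Suppose that along a sequence $\tau_n\to0$ the metrics $g_{q(\tau_n)}+h(\tau_n)$ have Killing fields $Z_n\notin\mathfrak k_0$. We may assume that $Z_n\perp\mathfrak k_0$ and $\|Z_n\|_{C^2(\mathcal K)}=1$. If $W_n$ is the component of $Z_n$ orthogonal to $\mathfrak k$, then
\[\mathcal L_{W_n}g_{q(\tau_n)}=-\mathcal L_{Z_n}h(\tau_n),\]
and so $W_n=O(\varepsilon_n)$ in $C^2$ by \eqref{korn}. Along a subsequence, $Z_n$ converges to some $Z\in\mathfrak k\setminus\mathfrak k_0$, and $W_n/\varepsilon_n$ converges in $C^1$ to a field $W$ such that
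\[\mathcal L_Wg_{q^\ast}=-2r^2\,dt\cdot\mathcal L_ZB.\]
We project this equation onto the type $E_k$, $k\geq3$. The corresponding component of $W$ is tangent to the spheres and dual to an element of $E_k$ on each of them. By the spherical part of the equation it is a Killing field of $\sigma$, and so it vanishes. Hence $\mathcal L_ZB(r)=0$ for $2\leq r\leq3$. As $B$ is analytic and not identically zero, this contradicts Lemma \ref{groups}. Thus $\mathfrak k_0$ is the full space of Killing fields for small $\tau>0$.

The only elements of $\mathfrak k_0$ that are timelike near infinity are multiples of $\partial_t$. The one-form $\xi=g(\partial_t,\cdot)$ equals $-f\,dt+\varepsilon r^2B+o(\varepsilon)$. The part of $\xi\wedge d\xi$ without $dr$ is therefore $-\varepsilon fr^2\,dt\wedge d_{S^3}B+o(\varepsilon)$. This is not zero because $B$ is coexact, and so $g$ is not static.

The flux integral for the angular momentum over each coordinate sphere is a $\Gamma$-invariant linear form on $\so(4)$, and it vanishes by (A2). Finally, the mass and the charge are multiples of the fluxes of ${*d\xi}$ and ${*F}$ at infinity. By Stokes' theorem and \eqref{EMCS}, each is the flux through $r=2$ plus the integral of an expression that is quadratic in $F$, and so $O(r^{-5})$. Hence they exist and depend continuously on $\tau$. The masses and charges of the non-extremal Reissner--Nordstr\"om solutions form an open subset of $\R^2$, which completes the proof.
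\end{proof}

\appendix
\section{Static and pure gauge perturbations}
We prove here the two facts that were used in Lemma \ref{kernel}.

\begin{lemma}\label{gauge}
Let $u\in\ker L_q$. If $u=K_0(V,\phi)$ on $\mathcal O$ for a smooth $t$-independent pair $(V,\phi)$, then $u=0$.
\end{lemma}

\begin{proof}
By averaging we may assume that $(V,\phi)$ is $\Gamma$-invariant. By \eqref{prolong}, the pair $(V,\nabla V)$ satisfies along every curve a linear differential equation whose coefficients are smooth on $M$. So it is bounded near $\{\rho=0\}$, and then Lipschitz there, because this set has codimension two. It follows from \eqref{prolong} that $V$ extends smoothly to $M$, and then so does $\phi$.

At infinity, \eqref{prolong} reads $\partial^2V=O(r^{-3})\,\partial V+O(r^{-4})\,V+O(r^{-5/2})$. By Gronwall's lemma $\partial V$ is bounded. Two integrations give $V=V_0+O(r^{-1/2})$, with derivatives, where $V_0$ is affine in $x$. As $\mathcal L_Vg_q$ decays, $V_0$ is the sum of a Killing field of $\R^4$ and a multiple of $\partial_\theta$. The first summand vanishes by (A1) and (A2). The second can be subtracted from $V$ at the cost of changing $\phi$. Now $d\phi=O(r^{-3/2})$, so after subtracting a constant we have $(V,\phi)\in C^2_{1/2}$. Since $D_qK_0(V,\phi)=D_qu=0$, the assertion follows from \eqref{FP}.
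\end{proof}

The next lemma is a linearised static uniqueness theorem. In the vacuum case, such a statement was obtained by a mode analysis in \cite{Kodama}. We give a direct proof, which uses a Harrison transformation and the conformally cylindrical picture of \cite{AM}.

\begin{lemma}\label{static}
Every even element $u$ of $\ker L_q$ vanishes.
\end{lemma}

\begin{proof}
We write the fields $(g_q,A_q)+\varepsilon u$ as $g=-N^2dt^2+N^{-1}\gamma$ and $A=\psi\,dt$, and we denote $\partial_\varepsilon|_{\varepsilon=0}$ by a dot. All field equations below hold up to $O(\varepsilon^2)$. For such fields, \eqref{EMCS} says that $(N,\psi)$ is a harmonic map from $\gamma$ to the metric $N^{-2}(dN^2-d\psi^2)$, and that $\Ric_\gamma$ is $\frac32$ times the pull-back of this metric.

Let $c=q/\kappa$. Applying $z\mapsto z/(1+cz)$ to both $\psi+N$ and $\psi-N$ is an isometry of the target. It gives
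\[\widehat N=\frac N\Lambda,\qquad\widehat\psi=\frac{\psi+c(\psi^2-N^2)}\Lambda,\qquad\Lambda=(1+c\psi)^2-c^2N^2.\]
For \eqref{RN} we have $\widehat\psi=0$. So the variation $\chi$ of $\widehat\psi$ solves $\dv_\gamma(\widehat N^{-2}\nabla\chi)=0$. It tends to $0$ as $r\to1$ and as $r\to\infty$, and hence $\chi=0$ by the maximum principle. We are left with the vacuum equations $\Ric_\gamma=\frac32(d\log\widehat N)^2$ and $\Delta_\gamma\log\widehat N=0$.

We define $s$ and $\widetilde\gamma$ by $\widehat N=\kappa\tanh s$ and $\gamma=\kappa\sinh s\cosh s\;\widetilde\gamma$. For \eqref{RN} this gives $r^2=q^2+\kappa\cosh^2s$ and the half-cylinder $\widetilde\gamma=ds^2+\sigma$. In terms of $\widetilde\gamma$ the equations become
\begin{equation}\label{cyl}
\Delta s=0,\qquad\Ric=2\coth(2s)\,\nabla^2s-2\,ds^2+2|\nabla s|^2\,\widetilde\gamma.
\end{equation}
Note that $\widetilde\gamma$ is $\Lambda(1-\widehat N^2/\kappa^2)$ times the spatial part of $g$. So the variations of $s$ and $\widetilde\gamma$ are smooth up to $s=0$, and they are $O(r^{1/2})=O(e^{s/2})$ together with all derivatives on the cylinder.

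Let $P=|\nabla s|^2$. By \eqref{cyl} and Bochner's formula,
\[\Delta P-2\coth(2s)\langle\nabla s,\nabla P\rangle=2|\nabla^2s|^2.\]
On the cylinder we have $P=1$ and $\nabla^2s=0$, and so
\[\bigl(\partial_s^2-2\coth(2s)\,\partial_s+\Delta_\sigma\bigr)\dot P=0.\]
As $g$ is smooth on $M$ and $N=\kappa|\partial_\theta|$, we have $|dN|_g=\kappa$ at $\rho=0$ for all small $\varepsilon$. Hence $P=1$ there, and $\dot P=0$ at $s=0$. The function $\cosh2s$ solves the same equation as $\dot P$ and grows faster. Comparison with its small multiples gives $\dot P=0$.

We subtract the Lie derivative along $\dot s\,\partial_s$ to achieve $\dot s=0$. Then the $ss$-component of the variation of $\widetilde\gamma$ vanishes, because $\dot P=0$. Its mixed components are removed by a vector field tangent to the spheres, obtained by integration from $s=0$. These steps preserve the smoothness up to $s=0$ and the bound $O(e^{s/2})$. What remains is a family $\eta(s)$ of symmetric tensors on $S^3$. The first equation in \eqref{cyl} and the mixed part of the second show that $j=\eta'$ is trace free and divergence free. The tangential part gives
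\begin{equation}\label{tang}
\eta''+2\coth(2s)\,\eta'=2\bigl(\Ric'_\sigma(\eta)-2\eta\bigr),
\end{equation}
where $\Ric_\sigma'$ is the linearised Ricci tensor. In particular $j(0)=0$. We have $2\Ric'_\sigma(j)=\nabla^\ast\nabla j+6j$. Differentiating \eqref{tang} and writing $C=\coth2s$, we obtain
\[j''+2Cj'=\nabla^\ast\nabla j+(4C^2-2)\,j.\]
So $y=\|j\|_{L^2(S^3)}$ satisfies $y''+2Cy'\geq(4C^2-2)y$ wherever $y>0$. Since $\frac49+\frac43C<4C^2-2$ for $C\geq1$, the function $e^{-2s/3}y$ has no positive local maximum. It tends to $0$ at both ends, and therefore $j=0$.

Now \eqref{tang} says that the constant tensor $\eta$ is an infinitesimal Einstein deformation of the round $S^3$. Hence it is a Lie derivative of $\sigma$. Altogether, the variation of $(\gamma,\widehat N,\widehat\psi)$, and so that of $(g,A)$, is a Lie derivative along a $t$-independent vector field on $\mathcal O$. Lemma \ref{gauge} shows that $u=0$.
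\end{proof}

\end{document}
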